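\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs,amsthm}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}{Lemma}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{coro}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defi}{Definition}[section]
\numberwithin{equation}{section}
\DeclareMathOperator{\tb}{tb}

\title{Shuffles of rectangular diagrams and monotonic simplification of arbitrary links}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We define complexity preserving transformations of rectangular diagrams of links, called shuffles, which permute blocks of columns and blocks of rows by a rule read off from a tiled torus. For every link type, we prove that all but finitely many rectangular diagrams can be simplified by exchange moves, at most one shuffle, and a destabilization. So, once shuffles are allowed, monotonic simplification takes every diagram of a given link into a finite list.
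\end{abstract}

\section*{Introduction}

By a theorem of I.\,Dynnikov~\cite{dyn06}, exchange moves and destabilizations suffice to make any rectangular diagram of the unknot trivial. For other links, this monotonic simplification may stop at a non-minimal diagram; see~\cite{hk} for examples. The method would retain its meaning if, for each link type, there were only finitely many diagrams at which it can stop. This finiteness is conjectured by I.\,Dynnikov and M.\,Prasolov in~\cite{dp26}. It is equivalent to the finiteness of the set of non-destabilizable Legendrian types in each topological type, and it holds, for instance, for torus knots and twist knots, whose Legendrian representatives have been classified (see~\cite{hk}).

Another way to approach general links is to allow more moves that do not increase the complexity. This was a motivation for the flypes of~\cite{dy03} and for the multiflypes of I.\,Dynnikov and V.\,Sokolova~\cite{ds}. These moves help in examples, but the cited papers contain no simplification theorem for them. The general results available are of a different nature. V.\,Colin, E.\,Giroux, and K.\,Honda~\cite{cgh} prove finiteness for Legendrian knots when the Thurston--Bennequin number is fixed. M.\,Lackenby~\cite{lack} bounds the number of Reidemeister moves polynomially for each link type, with no claim of monotonicity.

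Here we introduce a family of complexity preserving moves, called shuffles, and prove that, with these moves added, the finiteness conjecture holds for every link type (Theorem~\ref{main-th} and Corollary~\ref{main-coro}). The size of the terminal diagrams is bounded in terms of the crossing number.

Geometrically, a shuffle cuts the three-sphere along a torus disjoint from the link and glues it back with a shift. The proof has three parts. First, we show that a non-destabilizable Legendrian link with very negative Thurston--Bennequin number has, in its complement, a solid torus that can be reglued in two ways, each making the link destabilizable. The starting point for this is the fibered prism technique of~\cite{cgh}. Second, the bypass relation of K.\,Honda, W.\,Kazez, and G.\,Mati\'c~\cite{hkm} implies that one of the two regluings is tight. Third, we show that tightness forces the regluing to be a move of rectangular diagrams. This part relies on the theory of rectangular diagrams of surfaces~\cite{dp17,dp21}.

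\section{Preliminaries}

Let $\theta,\varphi$ be the angular coordinates on $\mathbb T^2=\mathbb S^1\times\mathbb S^1$, and let $[x;y]$ be the arc of $\mathbb S^1$ going from $x$ to $y$. Circles $\theta=\mathrm{const}$ are \emph{meridians}, and circles $\varphi=\mathrm{const}$ are \emph{longitudes}. \emph{A rectangular diagram of a link} is a finite set $R\subset\mathbb T^2$ of signed points, called vertices, such that each meridian and each longitude contains either no vertices or two of opposite signs. We use exchange moves and destabilizations as in~\cite{dyn06,dp26}, and we count diagrams up to orientation preserving reparametrizations of $\theta$ and $\varphi$.

Put $N=\mathbb T^2\times[0;1]$, with third coordinate $z$. We obtain $\mathbb S^3$ from $N$ by collapsing each meridian at $z=1$ and each longitude at $z=0$ to a point. The two resulting circles are \emph{the axes}; they are parametrized by $\theta$ and $\varphi$, respectively. For $v\in\mathbb T^2$, let $\widehat v$ be the image of $\{v\}\times[0;1]$. The link represented by $R$ is $\widehat R=\bigcup_{v\in R}\widehat v$. It is Legendrian for both contact structures
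$$\xi_\pm=\ker\bigl(z\,d\theta\pm(1-z)\,d\varphi\bigr),$$
which are the standard one and its mirror image. Its Legendrian types are denoted by $\mathscr L_\pm(R)$. They are preserved by exchange moves. The Thurston--Bennequin number $\tb_\pm$ is computed with the orientation given by $\xi_\pm$, and we have
\begin{equation}\label{tb-eq}
\tb_+(\widehat R)+\tb_-(\widehat R)=-|R|/2.
\end{equation}
Contact terms used without a sign refer to $\xi_+$.

\emph{A rectangle} is a set $r=I\times J\subset\mathbb T^2$, where $I,J$ are closed arcs. Two rectangles are \emph{compatible} if they meet in common vertices only, or in a rectangle containing no vertex of either. In the latter case, we say that $r'=I'\times J'$ \emph{passes over} $r=I\times J$ if $I'\subset I$ and $J\subset J'$.

\emph{A rectangular diagram of a closed surface}~\cite{dp17} is a finite set $\Pi$ of pairwise compatible rectangles in which each vertex is shared by two rectangles. Meridians and longitudes containing vertices are called \emph{occupied levels}. Each of them is covered by an even number of sides of rectangles. The associated surface $\widehat\Pi\subset\mathbb S^3$ is composed of quadrilateral \emph{tiles}, one for each $r\in\Pi$. The interior of the tile is a graph over the interior of $r$, and its edges are the arcs $\widehat v$ with $v$ a vertex of $r$. The vertices of this tiling lie on the axes and correspond to the occupied levels. Diagrams of surfaces with boundary are defined similarly.

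The surface $\widehat\Pi$ is convex for both $\xi_+$ and $\xi_-$. In each tile, the dividing set $\delta_+$ joins the bottom left edge to the top right one, and $\delta_-$ joins the other two edges. We need the following results of Dynnikov and Prasolov.

\begin{enumerate}
\item[(D1)] Any $\xi_+$-Legendrian type and any $\xi_-$-Legendrian type of the same topological type are represented by a single diagram \cite[Theorem~7]{dp13}. By~\eqref{tb-eq}, the sum of their Thurston--Bennequin numbers is negative.
\item[(D2)] If $\mathscr L_+(R)$ is a stabilization, then $R$ admits a destabilization after some exchange moves \cite[Corollary~1]{dp13}.
\item[(D3)] Let $F$ be a convex surface whose Legendrian boundary contains a link $L$ of type $\mathscr L_+(R)$. Suppose that, relative to the framing given by $F$, both Thurston--Bennequin numbers of each component of $\widehat R$ are non-positive. Then an isotopy through convex surfaces takes $F$ to a surface given by a rectangular diagram, and $L$ to $\widehat R$ \cite{dp17}.
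\item[(D4)] The following two moves of diagrams of surfaces, and their analogues with $\theta$ and $\varphi$ interchanged, preserve the surface up to isotopy through convex surfaces and change the boundary only by exchange moves~\cite{dp21}. Both involve rectangles $[\theta_1;\theta_2]\times[\varphi_1;\varphi_2]$ and $[\theta_2;\theta_3]\times[\varphi_2;\varphi_1]$ with $\theta_2\in(\theta_1;\theta_3)$. If these contain no vertices of the diagram, and their vertices lie outside its rectangles, \emph{an exchange move} swaps the intervals $(\theta_1;\theta_2)$ and $(\theta_2;\theta_3)$. If they belong to the diagram, and $\theta_2$ gives the only occupied meridian in $(\theta_1;\theta_3)$, \emph{a wrinkle reduction} deletes them and merges the levels $\theta_1$ and $\theta_3$.
\end{enumerate}

We use freely the basic theory of convex surfaces \cite{gi91,ho1} (flexibility, Legendrian realization, edge rounding) and the uniqueness of tight contact structures on the ball and the three-sphere~\cite{el}. We also use the following facts.

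\begin{enumerate}
\item[(C1)] A contact manifold can be cut along a convex torus and reglued by any orientation preserving diffeomorphism $s$ that preserves the positive and the negative regions. The result depends only on the isotopy class of $s$ among such maps.
\item[(C2)] Consider an arc on the convex boundary of a tight ball that meets the dividing circle at its ends and at one more point. Such arcs are of two mirror symmetric kinds, distinguished by the cyclic order of the three points. For one kind, a bypass attached from the inside would be trivial, and such a bypass does exist in the ball~\cite{ho3}. For the other kind, it is a bypass attached from the outside that is trivial.
\item[(C3)] A bypass attached to an arc of a Legendrian link or graph, or attached from the outside to its standard neighborhood along a ruling, gives a destabilization of this arc~\cite{eh}. A convex disc with Legendrian boundary and more than one dividing arc provides a bypass at each outermost dividing arc~\cite{ho1}.
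\item[(C4)] Let $\Delta$ be a disc. A tight contact structure on $\mathbb S^1\times\Delta$ with convex boundary and dividing curves parallel to $\mathbb S^1$ is isotopic to an $\mathbb S^1$-invariant one. Such structures correspond bijectively to non-crossing chord diagrams on $\Delta$ with given endpoints, the chords being the dividing arcs of $\Delta$ \cite{gi01,ho2}.
\end{enumerate}

\section{Definition of a shuffle and the main result}

A rectangular diagram $\Pi$ of a closed connected surface is called \emph{flat} if each occupied level contains exactly four vertices. Then four tiles meet at every vertex of $\widehat\Pi$, so $\widehat\Pi$ is a torus, tiled as the quotient of the unit square grid by a lattice of translations. Tori with tilings of this kind go back to~\cite{bm}; for rectangular diagrams, see~\cite{kaza}.

Call one side of $\widehat\Pi$ in $\mathbb S^3$ \emph{inner}, and the other \emph{outer}. The occupied levels cut each axis into arcs, which are alternately inner and outer. For $r=[\theta_1;\theta_2]\times[\varphi_1;\varphi_2]\in\Pi$, the arc starting at $\theta_1$ is on the upper side of the tile, and the arc starting at $\varphi_1$ is on its lower side.

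By \emph{a shift} of $\Pi$ we mean a translation $s$ of the grid by a vector from $(2\mathbb Z)^2$. The labelling of the edges of a tile (bottom left, top right, and so on) determines that of its neighbors, and repeats after two steps in either direction. Tiles with inner and outer upper side alternate. Hence $s$ permutes the rectangles, the occupied meridians, and the occupied longitudes, respecting all these data.

Write $r\to r'$ if $r'$ passes over $r$ and, at some common interior point, no other rectangle of $\Pi$ passes between them. This arrow is \emph{inner} or \emph{outer} according to the upper side of the tile of $r$.

\begin{defi}
A shift $s$ is \emph{admissible} if the following directed graph on the set $\Pi$ has no directed cycle. Its edges are all outer arrows $r\to r'$, and the arrows $s^{-1}(r)\to s^{-1}(r')$ for all inner arrows $r\to r'$.
\end{defi}

Given a shift $s$, reassemble the arcs of each axis as follows, where $x$ runs over the occupied levels:
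\begin{enumerate}
\item an outer arc ending at $x$ is followed by the inner arc starting at $s(x)$;
\item an outer arc starting at $x$ is preceded by the inner arc ending at $s(x)$.
\end{enumerate}
If the arcs of each axis form a single circle again, we get two interval exchange maps $f_\theta,f_\varphi$ of $\mathbb S^1$, defined up to rotation.

\begin{prop}\label{shuffle-prop}
Let $s$ be an admissible shift of a flat diagram $\Pi$. Then the arcs of each axis are reassembled into a single circle. If a rectangular diagram of a link $R$ is disjoint from the rectangles of $\Pi$, then $R'=(f_\theta\times f_\varphi)(R)$ represents the same oriented link type as $R$.
\end{prop}

The passage $R\mapsto R'$ is called \emph{a shuffle}. It permutes the columns and the rows of $R$, so $|R'|=|R|$. Our main result is the following.

\begin{theo}\label{main-th}
There is a polynomial $P$ with the following property. Let $R$ be a rectangular diagram of a link that admits a connected planar diagram with $c\geqslant1$ crossings. If $|R|>2^{P(c)}$, then $R$ admits a destabilization after a sequence of exchange moves and at most one shuffle.
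\end{theo}

Every link has such a planar diagram, so the next statement is immediate.

\begin{coro}\label{main-coro}
For every link type $\mathscr L$, there is a finite list of rectangular diagrams such that a diagram represents $\mathscr L$ if and only if it can be taken into this list by exchange moves, shuffles, and destabilizations.
\end{coro}

The shuffles that we need come from the following operation. \emph{A switch} is a solid torus in $(\mathbb S^3,\xi_+)$ as in~(C4) whose chord diagram consists of three parallel chords. \emph{Turning} the switch means cutting it out and gluing it back by a map that is isotopic to the identity and moves each of the six dividing curves by two positions. There are two directions in which to turn. They replace the chord diagram by the other two diagrams of three parallel chords on the same six points.

\begin{prop}\label{switch-prop}
Let $V$ be a switch disjoint from a Legendrian link $L$ of type $\mathscr L_+(R)$.
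\begin{enumerate}
\item[(i)] At least one of the two turns of $V$ gives a tight contact structure $\xi'$ on $\mathbb S^3$.
\item[(ii)] For any such $\xi'$, exchange moves followed by one shuffle take $R$ to a diagram $R'$ such that $\mathscr L_+(R')$ is the type of $L$ in $(\mathbb S^3,\xi')\cong(\mathbb S^3,\xi_+)$, and $\mathscr L_-(R')=\mathscr L_-(R)$.
\end{enumerate}
\end{prop}

\begin{prop}\label{exist-prop}
There is a polynomial $P_0$ with the following property. Let $L$ be a Legendrian link whose topological type admits a connected planar diagram with $c\geqslant1$ crossings. If $L$ is not a stabilization and $\tb_+(L)<-2^{P_0(c)}$, then there is a switch disjoint from $L$ such that $L$ becomes a stabilization after either turn.
\end{prop}

Propositions~\ref{shuffle-prop} and~\ref{switch-prop} are proved in Section~\ref{reglue-sec}. Proposition~\ref{exist-prop} and Theorem~\ref{main-th} are proved in Section~\ref{proof-sec}.

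\section{An example}

The contact structure $\xi_+$ is invariant under the circle action $(\theta,\varphi)\mapsto(\theta+t,\varphi-t)$. In the orbit space $\mathbb S^2$, the Legendrian orbits form the circle $\Gamma=\{z=1/2\}$. Choose a disc $\Delta\subset\mathbb S^2$ meeting $\Gamma$ in three parallel chords. Its preimage is a switch. Number the points of $\Gamma\cap\partial\Delta$ cyclically so that the chords are $23$, $41$, $65$, and the arcs of $\Gamma$ outside $\Delta$ are $12$, $36$, $54$. Let $L_1,L_2,L_3$ be orbits over points of the latter three arcs. They form the three-copy of the Legendrian unknot with $\tb_+=-1$.

One of the turns replaces the chords by $25$, $43$, $61$. The new curve $\Gamma$ is again connected, so the new contact structure is equivariantly isomorphic to $\xi_+$ by~\cite{lutz}. The three orbits now follow along $\Gamma$ in the order $L_1,L_3,L_2$. The other turn splits $\Gamma$ into three circles.

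By Proposition~\ref{switch-prop}, exchange moves and one shuffle therefore transpose two components of the three-copy. By a theorem of K.\,Mishachev~\cite{mish}, no Legendrian isotopy does this. So, for links with numbered components, this shuffle is not a composition of exchange moves.

\section{Shuffles as regluings}\label{reglue-sec}

\subsection{Preparations}
Let $\Pi$ be a flat diagram whose rectangles are disjoint from $R$. We shape the tiles so that a shift becomes a symmetry of both contact structures.

In each rectangle $r=I\times J$ of $\Pi$, choose a point, \emph{the center}, not lying on an occupied level. Let $4\varepsilon$ be less than the distance between any two parallel occupied levels, and less than the distance from any center to any occupied level. Choose a smooth function $p_r$ on $I$ such that:
\begin{enumerate}
\item $0<p_r\leqslant|I|$ in the interior of $I$, where $|I|$ is the length of $I$;
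\item $p_r$ equals the distance to $\partial I$ where this distance is at most $\varepsilon$, and equals $|I|$ where it is at least $2\varepsilon$;
\item the flow of $p_r\partial_\theta$ takes time $C$ to travel between the center and either of the two points at distance $\varepsilon$ from $\partial I$.
\end{enumerate}
Here $C$ is a large constant, common to all rectangles. The last condition is met by making $p_r$ small somewhere at distance between $\varepsilon$ and $2\varepsilon$ from $\partial I$. Choose $q_r$ on $J$ in the same way, and define the tile over $r$ by
\begin{equation}\label{tile-eq}
z\,p_r(\theta)=(1-z)\,q_r(\varphi).
\end{equation}
If $r'$ passes over $r$, then $p_{r'}<p_r$ and $q_{r'}>q_r$ on $r\cap r'$, so the tile of $r'$ lies above that of $r$. Near a vertex of $\Pi$, placed at the origin, both adjacent tiles satisfy the same equation $z\theta=\pm(1-z)\varphi$. So the tiles form a smooth properly embedded surface $T\subset N$. It is tangent to $\xi_+$ along the top left and bottom right edges of the tiles, and to $\xi_-$ along the other edges.

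A local diffeomorphism $(f(\theta),g(\varphi))$ with $f',g'>0$ has \emph{a lift} to $N$, given by
$$(\theta,\varphi,z)\mapsto(f(\theta),g(\varphi),\tilde z),\qquad \tilde zf':(1-\tilde z)g'=z:(1-z).$$
The lift preserves $\xi_+$, $\xi_-$, the foliations $d\theta=0$ and $d\varphi=0$, and the oriented \emph{vertical} foliation by the segments $\{v\}\times[0;1]$.

Let $T_1,T_2$ be two surfaces constructed as above, with the same $\varepsilon$ and $C$ but possibly different centers, and let $s$ be a shift. There is a unique product map $r\to s(r)$ taking the center and the vector fields $p\,\partial_\theta$, $q\,\partial_\varphi$ used for $T_1$ to those used for $T_2$. By conditions~(2) and~(3), each of its two factors is a translation near the ends of its interval. Hence the lifts of these maps fit together into a diffeomorphism $\tilde s$ from a neighborhood of $T_1$ to a neighborhood of $T_2$. It takes $T_1$ to $T_2$, and the inner side to the inner side.

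Glue the part of $N$ outside $T_1$ to the part of $N$ inside $T_2$ by $\tilde s$, and call the result $N^s$. It inherits the three foliations, the two contact structures, and the vertical segments over the vertices of $R$. Collapsing the boundary circles of $N^s$ gives the sphere $\mathbb S^3$ cut along $\widehat\Pi$ and reglued by $s$. A translation of a torus is isotopic to the identity. So the collapsed manifold is a three-sphere, and the link in it has the same topological type as $\widehat R$.

\begin{lemm}\label{convex-lem}
For either sign, the collapse of $(N^s,\xi_\pm)$, together with the link, is the contact manifold $(\mathbb S^3,\xi^s_\pm)$ obtained from $(\mathbb S^3,\xi_\pm)$ by regluing along the convex torus $\widehat\Pi$ by $s$, as in~\emph{(C1)}.
\end{lemm}

\begin{proof}
We treat $\xi_+$. The collapse is a contact cut~\cite{lerman}, which involves the following choice. Parametrize each meridian at $z=1$ by an angle $b$, up to rotation, and extend $b$ vertically. Write $\xi_+=\ker(d\theta+\rho\,db)$, and declare $(\theta,\sqrt\rho\,e^{ib})$ to be smooth coordinates near the axis. Proceed similarly at $z=0$. The choice $b=\varphi$ gives the usual smooth structure. All choices form a connected set, so Gray's theorem identifies the resulting contact manifolds and Legendrian link types.

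For any choice, $T$ collapses to a $C^1$-surface, since near the axis it is the graph $\theta=\mathrm{const}+\rho\,h(b,\rho)$ with $h$ smooth. Let $K$ be the union of the top left and bottom right edges of the tiles. It contains all vertices of the tiling, and $T$ is tangent to $\xi_+$ along $K$. So the characteristic foliation has non-zero divergence near $K$. The complement $T\setminus K$ consists of open annuli whose cores are the components of $\delta_+$. Every leaf in such an annulus runs from one end of it to the other, because inside a tile it projects to a curve of negative slope. Thus $K$ has arbitrarily small neighborhoods with boundary transverse to the foliation, outside which the foliation is a product. By Giroux's criterion, $T$ and its $C^1$-small smoothings are convex with dividing set $\delta_+$.

The tiles of~\cite{dp17} are graphs over the same rectangles with the same tangent planes along the edges. So this argument also applies to the surfaces interpolating between them and~\eqref{tile-eq}. Hence, for all choices, $T$ is equivalent to $\widehat\Pi$ as a convex torus in the complement of the link.

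Finally, use the usual collapse for the copy of $N$ containing $T_1$. For the copy containing $T_2$, choose the angles near the occupied levels to be the images under $\tilde s$ of the usual ones. Then $\tilde s$ descends to a smooth contactomorphism between neighborhoods of the two tori. So the gluing is the one in~(C1).
\end{proof}

\subsection{Proof of Proposition~\ref{shuffle-prop}}
A vertical leaf of $N^s$ either is an edge of a tile or is transverse to the gluing surface. In the second case, its successive passages through the interiors of tiles define a directed path in the graph from the definition of admissibility. This graph has no cycles, so every vertical leaf is a compact segment joining the bottom boundary to the top one. Therefore $N^s\cong Y\times[0;1]$ for a closed surface $Y$, which is connected since $N^s$ is.

The top boundary is fibered by meridians over the reassembled $\theta$-axis, and the bottom boundary is fibered by longitudes over the reassembled $\varphi$-axis. So both reassembled axes are connected, and $Y$ is a torus. Let $\theta',\varphi'$ be the arc length coordinates on them, extended to $N^s$ along the vertical leaves. Their level sets are the leaves of the foliations inherited from $d\theta=0$ and $d\varphi=0$, which are transverse. Hence $(\theta',\varphi'):Y\to\mathbb T^2$ is a covering. Its degree is the intersection number of the two collapsed families of circles, that is, the order of the first homology group of the collapsed manifold. This manifold is $\mathbb S^3$, so the degree is one.

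Locally, $\theta'$ and $\varphi'$ are increasing functions of $\theta$ and $\varphi$, respectively. Therefore
$$\xi_\pm=\ker\bigl(z'd\theta'\pm(1-z')\,d\varphi'\bigr)$$
for a function $z'$ that grows from $0$ to $1$, with positive derivative, along every vertical leaf. Thus $(\theta',\varphi',z')$ identifies $N^s$ with $N$, together with both contact structures. The segment over a vertex $(\theta,\varphi)\in R$ goes to the segment over $(f_\theta(\theta),f_\varphi(\varphi))$. This proves the proposition.\qed

\smallskip
Together with Lemma~\ref{convex-lem}, this argument also shows that
\begin{equation}\label{type-eq}
\mathscr L_\pm(R')\text{ is the Legendrian type of }\widehat R\text{ in }(\mathbb S^3,\xi_\pm^s).
\end{equation}

\subsection{Tightness implies admissibility}

\begin{lemm}\label{adm-lem}
If $\xi_+^s$ and $\xi_-^s$ are both tight, then $s$ is admissible.
\end{lemm}

\begin{proof}
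Suppose there is a directed cycle, and take one without repeated nodes. Outer and inner arrows alternate on it, so each of its nodes is incident to one arrow of each kind.

For each outer arrow $r\to r'$ of the cycle, take a generic point at which $r'$ passes immediately over $r$. Use it as the center of both $r$ and $r'$ in the construction of $T_1$. For each inner arrow $s(r)\to s(r')$ contributing to the cycle, choose the centers of $s(r)$ and $s(r')$ for $T_2$ in the same way.

The map $\tilde s$ matches the centers. So the vertical segments over the chosen points close up to a knot in the interior of $N^s$. This knot is Legendrian for both contact structures. They are transverse to each other along it, so they give it the same framing, and $\tb_++\tb_-=0$. Both structures are tight and hence standard. This contradicts~(D1).
\end{proof}

\subsection{Proof of Proposition~\ref{switch-prop}}
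(i) Let $\zeta_0,\zeta_1,\zeta_2$ be the contact structures on $V$ given by the three diagrams of parallel chords, with $\zeta_0$ the original one. Their contact classes in sutured Floer homology with $\mathbb Z/2$ coefficients satisfy the bypass relation
$$c(\zeta_0)+c(\zeta_1)+c(\zeta_2)=0,$$
see \cite[Section~7]{hkm} and~\cite{math}. Apply the gluing theorem of~\cite{hkm} to the inclusion of $V$ in the complement of a Darboux ball. It gives a linear map to $\widehat{HF}(-\mathbb S^3)$ that takes $c(\zeta_i)$ to the contact class of the structure equal to $\zeta_i$ on $V$ and to $\xi_+$ elsewhere. The class of $\xi_+$ is non-zero, and the class of any overtwisted structure is zero~\cite{os}. So one of the two turned structures is tight.

(ii) Attach to each component of $L$ a narrow convex annulus with Legendrian boundary, relative to which the twisting of $\xi_+$ is $-1$. By~\eqref{tb-eq}, statement~(D3) applies to the union of these annuli and $\partial V$. We obtain a diagram of a surface whose closed component $\Pi$ represents $\partial V$ and whose boundary contains $R$.

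We now make $\Pi$ flat by the usual removal of two-valent vertices (cf.~\cite{bm,dyn06,dp21}). In a tiling of a torus by quadrilaterals, the average valence of a vertex is four. All valences are even. So, if $\Pi$ is not flat, some occupied level, say the meridian $\theta=\theta_2$, is covered by the sides of just two rectangles,
$$[\theta_1;\theta_2]\times[\varphi_1;\varphi_2]\quad\text{and}\quad[\theta_2;\theta_3]\times[\varphi_2;\varphi_1].$$
We have $\theta_1\ne\theta_3$, as $\widehat\Pi$ is not a sphere, and $\theta_2\in(\theta_1;\theta_3)$ by compatibility. The two rectangles contain no vertices except their own. So, for small $\varepsilon$, one exchange move from~(D4) swaps $(\theta_1-\varepsilon;\theta_2+\varepsilon)$ with $(\theta_2+\varepsilon;\theta_3-\varepsilon)$. A second one takes the meridians lying between the first two of our three levels to the right of the third. A wrinkle reduction then deletes the two rectangles.

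After finitely many such steps $\Pi$ is flat. The diagram $R$ has undergone only exchange moves, and the pair $(\widehat\Pi,\widehat R)$ is still equivalent to $(\partial V,L)$.

The six components of $\delta_+$ run along the rows of the square grid, and those of $\delta_-$ along the columns. Let $s$ be a translation by two steps along the columns. It moves each component of $\delta_+$ by two positions, so $\xi_+^s$ is obtained by turning $V$. Choose the direction so that $\xi_+^s=\xi'$. Since $s$ is isotopic to the identity through maps preserving $\delta_-$, the regluing changes neither $\xi_-$ nor the $\xi_-$-Legendrian type of the link. By Lemma~\ref{adm-lem}, $s$ is admissible, and~\eqref{type-eq} completes the proof.\qed

\section{Proof of Theorem~\ref{main-th}}\label{proof-sec}

Most of this section is the proof of Proposition~\ref{exist-prop}. A quantity is called \emph{bounded} if it is at most a universal polynomial in $c$. Subsections~\ref{prep-sec}--\ref{surf-sec} adapt the method of~\cite{cgh} to a link whose Thurston--Bennequin number is not fixed.

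\subsection{Preparations}\label{prep-sec}
Place a link near the projection sphere according to the given planar diagram, and join the two strands at each crossing by a vertical arc. This gives a trivalent graph with $3c$ edges. The regions of the diagram give $c+2$ discs, called \emph{faces}, which cut the exterior of the graph into two balls. Each edge is adjacent to faces two or four times. Frame the graph by a ribbon that is vertical along the link and makes a quarter turn along each crossing arc.

Move this picture by a diffeomorphism so that the link becomes $L$. Twisting it about $L$, we make the ribbon tangent to $\xi_+$ along $L$, except in the interior of one edge of each component. Then we make the crossing arcs Legendrian and obtain a Legendrian graph $G\supset L$. Let $-n_e/2$ be the twisting of $\xi_+$ along an edge $e$ relative to the ribbon. For any sublink $K$ of $L$ with writhe $w(K)$, we have
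\begin{equation}\label{writhe-eq}
\tb_+(K)=w(K)-\frac12\sum_{e\subset K}n_e.
\end{equation}
Bennequin's inequality gives $\tb_+(K)\leqslant c$ for each component $K$, so $n_e\geqslant-4c$ for $e\subset L$. Stabilizing the crossing arcs, we achieve $n_e\geqslant0$ for them.

Call an edge \emph{long} if $n_e\geqslant100$. As long as some long crossing arc can be destabilized in its interior, in the complement of the rest of $G$, we destabilize it. This process terminates. Since $L$ is not a stabilization, we may assume that
\begin{equation}\label{min-eq}
\text{no long edge of $G$ can be destabilized.}
\end{equation}

We need the following model. For a disc $Q$, let $\mathscr P(Q)\cong Q\times\mathbb R$ be the universal cover of the space of tangent lines to $Q$, with the tautological contact structure. If $Q\subset\mathbb R^2$ and $u$ is the angle of the line, this structure is
\begin{equation}\label{model-eq}
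\ker(\cos u\,dy-\sin u\,dx).
\end{equation}
The fibers are Legendrian, and diffeomorphisms of discs lift to contactomorphisms. Given a metric on $Q$, we measure distances in a fiber by the angle divided by $\pi$. Over $\partial Q$, the distance from the tangent direction to $\partial Q$ is called \emph{the height}.

If $Q$ is a round disc, the radial vector field is contact. The corresponding dividing set on $\partial Q\times\mathbb R$ is the double helix formed by the points of half-integer height. A piece of this cylinder, of any length, is a standard neighborhood of an arc of the central fiber. A bypass attached to it from the outside along a fiber just removes one turn of the double helix.

Let $H$ be a standard neighborhood of $G$. Around each long edge $e$, its boundary contains \emph{a tube}, which is a ruled piece of the model cylinder whose length differs from $n_e$ by at most a constant. We arrange that the boundaries of the faces cross the tubes along rulings, called \emph{corner lines}. These cut the tubes into \emph{lanes}. We also arrange that each face boundary meets the dividing set, and that the total number of such intersections outside the tubes is bounded. This is possible because $|n_e|$ is bounded for the edges that are not long.

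Make the faces convex with Legendrian boundary. Cutting the exterior of $H$ along them and rounding the corners, we obtain two tight balls. The dividing set on the boundary of each is connected.

\subsection{Sleeves}
Let $B$ be one of the two balls, and let $\delta\subset\partial B$ be its dividing circle. The middle ruling of a lane is called its \emph{core}. By \emph{a sleeve} we mean an annulus in $\partial B$ with the following properties:
\begin{enumerate}
\item it passes alternately through lanes and faces, and through each lane at most once;
\item it looks like a piece of the model cylinder, with the cores as fibers and $\delta$ as the double helix, and with the same handedness.
\end{enumerate}

\begin{lemm}\label{sleeve-lem}
There is a bounded number of disjoint sleeves in $\partial B$ that contain all but a bounded number of the intersection points of $\delta$ with the cores.
\end{lemm}

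\begin{proof}
Let a core $\lambda$ meet $\delta$ successively at $x_1,\dots,x_m$. By (C2), (C3), and~\eqref{min-eq}, all subarcs from $x_{j-1}$ to $x_{j+1}$ are of the same kind, namely trivial from the outside. The subarcs $x_jx_{j+1}$ of $\lambda$ are chords lying alternately in the two hemispheres bounded by $\delta$. So the cyclic orders of the triples $(x_{j-1},x_j,x_{j+1})$ on $\delta$ alternate. In other words, the pair $\{x_j,x_{j+1}\}$ separates $x_{j-1}$ from $x_{j+2}$. By induction, the points follow on $\delta$ in the cyclic order
\begin{equation}\label{nest-eq}
x_1,x_3,x_5,\dots,x_6,x_4,x_2.
\end{equation}

Let $d_j$ be the arc of $\delta$ between $x_j$ and $x_{j+2}$ that contains no other point of $\lambda$. The arcs $d_j,d_{j+1}$ and the chords $x_jx_{j+1}$, $x_{j+2}x_{j+3}$ bound a quadrilateral $U_j$ in one of the hemispheres. These quadrilaterals have disjoint interiors. The union of a run of consecutive $U_j$ is an annulus crossed by $\lambda$, in which $\delta$ is a double helix with turns $d_j$. Its handedness is that of the model, since in both cases the bypasses along a fiber are trivial from the outside.

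Let $Z\subset\partial B$ consist of the ends of all cores and of one point on each arc of $\delta\cap\partial H$ that does not cross a core. Its cardinality is bounded, and so is the number of the $U_j$ meeting $Z$. Consider a maximal run of the remaining $U_j$, and another core $\lambda'$ entering it away from its ends.

No chord of $\lambda'$ has both ends on the same $d_j$. Indeed, by~\eqref{nest-eq} applied to $\lambda'$, either all later or all earlier points of $\lambda'\cap\delta$ would then lie on $d_j$, and $\lambda'$ would have an end in $U_{j-1}\cup U_j$. So $\lambda'$ crosses the annulus parallel to $\lambda$. It does so only once: by~\eqref{nest-eq} again, a full turn of $\delta$ that starts on $\lambda'$ has no interior point on $\lambda'$. Since the run avoids $Z$, between two successive cores the curve $\delta$ passes through exactly one face. Thus, after discarding ten quadrilaterals at each end (and discarding short runs altogether), we get a sleeve. We say that it is \emph{built on} $\lambda$.

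Number the cores. Keep a sleeve built on $\lambda$ only if $\lambda$ has the least number among the cores crossing it. If two sleeves overlap, the runs they come from share a full turn of $\delta$, so the sleeves are crossed by the same cores. If both are kept, they are built on the same core and hence coincide. So the kept sleeves are disjoint.

Finally, all but boundedly many points of $\lambda'\cap\delta$ lie in sleeves built on $\lambda'$. Within one turn along $\delta$, such a point is followed by a point of the core $\lambda$ with the least number crossing that sleeve. For fixed $\lambda$ and $\lambda'$ this correspondence is injective. So, with boundedly many exceptions, the latter point lies well inside a sleeve built on $\lambda$. This sleeve is kept, and it contains the original point.
\end{proof}

\subsection{A closed surface}\label{surf-sec}
We assign \emph{a prism} $\mathscr P(Q)$ to each tube and to each sleeve from Lemma~\ref{sleeve-lem}. Here $Q$ is a polygon with one side for each passage of the tube or the sleeve through a lane or a face. Give $Q$ a metric that is flat near the boundary and has geodesic sides of unit length. All angles are to be straight for a tube and right for a sleeve.

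Identify the tube or the sleeve with a part of $\partial Q\times\mathbb R$ so that the dividing arcs have half-integer heights. At a right angle, the heights over the two sides differ by $1/2$. This is also how the dividing arcs of a face and a lane interlace along a corner line, and edge rounding joins them by the same rule in both cases. So the identifications can be chosen to agree on the lanes, the faces, and the corner lines, up to changing the sign of the heights and adding integers to them. The prisms are glued accordingly, three of them around a corner line, with angles $\pi$, $\pi/2$, $\pi/2$. All prisms are oriented by the contact structure. Hence the gluing along two sides is the natural identification of tangent lines.

Each side of a prism covers a rectangle in a lane or a face, running from one corner line to another between two dividing arcs. \emph{A band} is a non-empty intersection of two such rectangles coming from opposite sides. \emph{A post} is a maximal segment of a corner line along which three prisms meet, together with the three bands between them.

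The numbers of prisms, bands, and posts are bounded. By Lemma~\ref{sleeve-lem}, the posts cover all corner lines except for a set of bounded length. Let $d$ be the number of posts. For a vector $y=(y_1,\dots,y_d)$ indexed by the posts, consider \emph{the matching equations} $My=0$. There is one equation for each band. It says that the sums of the $y_j$ over the posts at the two ends of the band are equal.

\begin{lemm}\label{lp-lem}
If $P_0$ is large enough, the matching equations have a non-negative integer solution $y$ such that the $j$th post has length at least $20y_j$ for all $j$, and $y_{j_0}>0$ for some post $j_0$ on a tube around an edge of $L$.
\end{lemm}

\begin{proof}
Let $w_j$ be the integer part of the length of the $j$th post. The two ends of a band have the same length, so the entries of $b=Mw$ are bounded. Those of $M$ belong to $\{0,\pm1\}$. By Cramer's rule, the extreme rays of the cone
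$$\{(y,t)\in\mathbb R_{\geqslant0}^{d+1}:My=tb\}$$
have integer generators with entries at most $D$, where $\log D$ is bounded. By Carath\'eodory's theorem, $(w,1)=\sum_k\mu_k(y^k,t^k)$, where the sum involves at most $d+1$ of these generators and $\mu_k\geqslant0$. The terms with $t^k>0$ contribute at most $D$ to any coordinate of $w$.

By~\eqref{writhe-eq}, if $P_0$ is large enough, some post $j_0$ on a tube around an edge of $L$ has $w_{j_0}>(20(d+1)+1)D$. Then some term has $t^k=0$, $y^k_{j_0}>0$, and $\mu_k\geqslant20$. Take $y=y^k$.
\end{proof}

Mark $y_j$ points on the $j$th post, at distance at least $20$ from one another and at least $10$ from its ends. In each band, join the marked points at one end to those at the other end, in order, by graphs of linear height functions. In each prism, these graphs close up to sections over $\partial Q$ that are at least $20$ apart. Extend them to sections over $Q$, for instance harmonically, so that they remain at least $20$ apart. We call these sections \emph{sheets}.

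The sheets fit together into a closed surface. It is orientable, since the sheets can be realized by disjoint discs in $H$ and in the two balls, which embeds the surface in $\mathbb S^3$. A sheet is a line field on a copy of $Q$, and these line fields agree along the sides. So the surface carries a line field without singularities, which we make smooth by a small perturbation.

Let $S$ be a component of this surface meeting the post $j_0$. It contains a sheet in the prism of an edge of $L$. Let $p\in S$ be the point where this sheet meets the central fiber, which represents $L$.

\subsection{A ruled annulus}

\begin{lemm}\label{annulus-lem}
For some $\eta>0$, there is a domain
$$W\cong\mathbb S^1\times[-\eta;\eta]\times[-3\pi;3\pi]\subset\mathbb S^3$$
with coordinates $(x,y,u)$ in which $\xi_+$ is given by~\eqref{model-eq} and $L\cap W=\{x=y=0\}$.
\end{lemm}

\begin{proof}
\emph{Step 1: a curve in $S$.} If the leaf of the line field through $p$ is closed, let $\gamma$ be this leaf. Otherwise the leaf meets a simple closed transversal, as does any non-closed leaf on a closed surface. In this case, slide the transversal along the leaf until it passes through $p$, and call it $\gamma$. In both cases, the tangent lines of $\gamma$ have a closed continuous lift to the prisms that stays within distance $1$ of the line field.

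Perturb $\gamma$ so that it is transverse to the sides of the sheets, misses their corners, and meets the central fibers of the tubes only at $p$. Then make it orthogonal to the sides. This can be done by turning its tangent through an angle less than $\pi$. The lift is now within distance $3$ of the sheets.

Over each point of $\gamma$, take the segment of the fiber of radius $4$ centered at the lift. Over each arc of $\gamma$ in a sheet, these segments form \emph{a strip} in the corresponding prism. The strips are disjoint, because $\gamma$ is simple and different sheets are at least $20$ apart. Each strip is ruled by Legendrian segments. It is tangent to the contact structure exactly along nine arcs, which lie at integer distances from the lift, and these tangencies are non-degenerate. The ends of the strips are disjoint segments in the bands, which we call \emph{windows}. Each window is an end of two strips and meets the dividing set at their nine tangency points. The windows in the lanes are Legendrian, and those in the faces are made so by Legendrian realization.

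\smallskip
\emph{Step 2: placing the strips in $\mathbb S^3$.} Let $X$ be $H$ or one of the two balls. Then $X$ is a standard neighborhood of a Legendrian graph in which the tubes, respectively the sleeves, surround distinct edges. For a ball, this graph is the planar tree dual to the sleeves, and the claim follows from the uniqueness of the tight structure. The neighborhood of an edge may be taken to be an arbitrarily long piece of the model cylinder.

Round the corners of each $Q$, and identify $Q$ with a round disc so that the normals to the sides and the ends of the arcs of $\gamma$ are radial. We obtain a model $X'$ of $X$ that contains all the relevant strips. Near $\partial X'$, the strips are invariant under a contact vector field transverse to $\partial X'$.

The boundaries of $X$ and $X'$ have the same dividing set and the same Legendrian windows. Attach invariant cylindrical ends to both. By Giroux's flexibility theorem, the results are contactomorphic by a map that commutes with translations near infinity and, for $X=H$, preserves $G$. The map can be chosen to match the cylinders over the windows near infinity. Indeed, the windows remain Legendrian under the linear interpolation of invariant contact forms by which that theorem is proved.

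Prolong the strips along these cylinders up to a high level and transfer them by this map. Then push this level down to $\partial X$ by the translation field, cut off inside $X$ and away from $G$. This puts the strips in $X$, with their ends on the windows.

\smallskip
\emph{Step 3: smoothing.} The union of the strips is an embedded annulus $A$; it is not a M\"obius band because $S$ is orientable. It meets $L$ in the ruling over $p$ only.

Identify a neighborhood of a window with its $1$-jet space. The two adjacent strips are swept out by the $1$-jets of a piecewise smooth one-parameter family of functions. At the window, the two one-sided derivatives of this family in the parameter have the same simple zeros and the same signs. Smoothing the family in the parameter therefore makes $A$ smooth and keeps it ruled, with nine circles of non-degenerate tangency.

In suitable coordinates, the characteristic foliation of $A$ is then defined by $\sin u\,dx$ on $\mathbb S^1\times[-4\pi;4\pi]$, and $L\cap A=\{x=0\}$. This is the characteristic foliation of the surface $y=0$ in~\eqref{model-eq}. The characteristic foliation determines the germ of the contact structure, so a thin neighborhood of the part $|u|\leqslant3\pi$ of $A$ is the required domain.
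\end{proof}

\subsection{End of the proof}
The contact structure on $W$ is invariant under translations in $x$. The rectangle
$$E=\{0\}\times[-\eta;0]\times[-5\pi/2;5\pi/2]$$
is convex with Legendrian boundary, and it meets $L$ exactly in its side $y=0$. Its dividing set consists of the five segments $u\in\pi\mathbb Z$. Let $\Delta$ be a disc in the interior of $E$ that meets each of the three middle segments in one chord and misses the other two. Then $V=\mathbb S^1\times\Delta$ is a switch disjoint from $L$.

Turn $V$ in either direction. By~(C4), the new contact structure on $W$ may again be taken invariant in $x$. So $E$ is still convex, and its dividing set changes by a rotation of the chord diagram in $\Delta$. In both rotated diagrams, two neighboring endpoints among the three that face $L$ are joined by a chord. Hence $E$ acquires an outermost dividing arc with both ends on $L$. By~(C3), $L$ becomes a stabilization. This proves Proposition~\ref{exist-prop}.

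Now put $P=P_0+2$, and let $|R|>2^{P(c)}$. By~\eqref{tb-eq}, one of the numbers $\tb_\pm(\widehat R)$ is less than $-2^{P_0(c)}$. The reflection $\varphi\mapsto-\varphi$ interchanges $\xi_+$ and $\xi_-$ and preserves each of our classes of moves. So we may assume that this number is $\tb_+(\widehat R)$.

If $\mathscr L_+(R)$ is a stabilization, we are done by~(D2). Otherwise, Proposition~\ref{exist-prop} provides a switch. By Proposition~\ref{switch-prop}, exchange moves and one shuffle take $R$ to a diagram $R'$ for which $\mathscr L_+(R')$ is a stabilization. Applying~(D2) to $R'$ proves Theorem~\ref{main-th}.\qed

\section{Concluding remarks}

Each multiflype of~\cite{ds} preserves one of the two Legendrian types of a diagram, and so does each shuffle used in our proof. The other type changes by turning a switch. By~(D1) and~\eqref{tb-eq}, a link type contains only finitely many Legendrian types with $\tb_+$ above a given bound. So Propositions~\ref{switch-prop}(i) and~\ref{exist-prop} give the following contact version of Corollary~\ref{main-coro}.

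\begin{coro}
For every link type $\mathscr L$, there are finitely many Legendrian links from which all Legendrian links of type $\mathscr L$ in $(\mathbb S^3,\xi_+)$ are obtained by stabilizations and by tightness preserving turns of switches in the complement.
\end{coro}

Theorem~\ref{main-th} bounds the size of the diagrams at which simplification stops, but it does not assert that they are minimal. It makes no claim about simplification by exchange moves alone. Admissibility of a given shift is checked in time polynomial in $|\Pi|$, but the proof does not estimate the size of the flat diagram $\Pi$ that is needed. Such an estimate in terms of $|R|$ would turn Corollary~\ref{main-coro} into a recognition algorithm for each link type that works by monotonic simplification only.

\begin{thebibliography}{99}
\bibitem{bm} J.\,Birman, W.\,Menasco. Special positions for essential tori in link complements. \emph{Topology} {\bf33} (1994), 525--556.
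\bibitem{cgh} V.\,Colin, E.\,Giroux, K.\,Honda. Finitude homotopique et isotopique des structures de contact tendues. \emph{Publ. Math. IH\'ES} {\bf109} (2009), 245--293.
\bibitem{dy03} I.\,Dynnikov. Recognition algorithms in knot theory. \emph{Russian Math. Surveys} {\bf58} (2003), 1093--1139.
\bibitem{dyn06} I.\,Dynnikov. Arc-presentations of links: monotonic simplification. \emph{Fund. Math.} {\bf190} (2006), 29--76.
\bibitem{dp13} I.\,Dynnikov, M.\,Prasolov. Bypasses for rectangular diagrams. A proof of the Jones conjecture and related questions. \emph{Trans. Moscow Math. Soc.} (2013), 97--144.
\bibitem{dp17} I.\,Dynnikov, M.\,Prasolov. Rectangular diagrams of surfaces: representability. \emph{Sb. Math.} {\bf208} (2017), 791--841.
\bibitem{dp21} I.\,Dynnikov, M.\,Prasolov. Rectangular diagrams of surfaces: distinguishing Legendrian knots. \emph{J. Topol.} {\bf14} (2021), 701--860.
\bibitem{dp26} I.\,Dynnikov, M.\,Prasolov. An algorithm for comparing Legendrian knots. arXiv:2309.05087.
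\bibitem{ds} I.\,Dynnikov, V.\,Sokolova. Multiflypes of rectangular diagrams of links. arXiv:2009.02247.
\bibitem{el} Ya.\,Eliashberg. Contact 3-manifolds twenty years since J.\,Martinet's work. \emph{Ann. Inst. Fourier} {\bf42} (1992), 165--192.
\bibitem{eh} J.\,Etnyre, K.\,Honda. Knots and contact geometry I: torus knots and the figure eight knot. \emph{J. Symplectic Geom.} {\bf1} (2001), 63--120.
\bibitem{gi91} E.\,Giroux. Convexit\'e en topologie de contact. \emph{Comment. Math. Helv.} {\bf66} (1991), 637--677.
\bibitem{gi01} E.\,Giroux. Structures de contact sur les vari\'et\'es fibr\'ees en cercles au-dessus d'une surface. \emph{Comment. Math. Helv.} {\bf76} (2001), 218--262.
\bibitem{ho1} K.\,Honda. On the classification of tight contact structures I. \emph{Geom. Topol.} {\bf4} (2000), 309--368.
\bibitem{ho2} K.\,Honda. On the classification of tight contact structures II. \emph{J. Differential Geom.} {\bf55} (2000), 83--143.
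\bibitem{ho3} K.\,Honda. Gluing tight contact structures. \emph{Duke Math. J.} {\bf115} (2002), 435--478.
\bibitem{hkm} K.\,Honda, W.\,Kazez, G.\,Mati\'c. Contact structures, sutured Floer homology and TQFT. arXiv:0807.2431.
\bibitem{hk} C.-S.\,Hsueh, M.\,Kegel. Monotone simplification of grid diagrams. arXiv:2612.09626.
\bibitem{kaza} A.\,Kazantsev. Essential tori in link complements: impossibility of detecting the satellite structure by monotonic simplification. arXiv:1005.5263.
\bibitem{lack} M.\,Lackenby. A polynomial upper bound on Reidemeister moves for each link type. arXiv:2602.09923.
\bibitem{lerman} E.\,Lerman. Contact cuts. \emph{Israel J. Math.} {\bf124} (2001), 77--92.
\bibitem{lutz} R.\,Lutz. Structures de contact sur les fibr\'es principaux en cercles de dimension trois. \emph{Ann. Inst. Fourier} {\bf27} (1977), no.~3, 1--15.
\bibitem{math} D.\,Mathews. Chord diagrams, contact-topological quantum field theory and contact categories. \emph{Algebr. Geom. Topol.} {\bf10} (2010), 2091--2189.
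\bibitem{mish} K.\,Mishachev. The $N$-copy of a topologically trivial Legendrian knot. \emph{J. Symplectic Geom.} {\bf1} (2003), 659--682.
\bibitem{os} P.\,Ozsv\'ath, Z.\,Szab\'o. Heegaard Floer homology and contact structures. \emph{Duke Math. J.} {\bf129} (2005), 39--61.
\end{thebibliography}

\end{document}
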